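\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sph}{\mathbb S^2}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lnew}{\lambda^{\mathrm{new}}}
\newcommand{\de}{\,\mathrm d}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Area}{Area}

\title[Meromorphic functions of index one]{Meromorphic functions of index one and\\ equality in the Yang--Yau inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact Riemann surface carrying a meromorphic function of degree $d$, the area-normalised first Laplace eigenvalue of any conformal metric is at most $8\pi d$. Equality in this bound of Yang and Yau corresponds to meromorphic functions of index one, of which examples were known in degrees one and two. We prove that they exist in every degree $d\ge2$ and every genus $\gamma\ge35(d-1)$. This range is optimal up to the value of the constant. We also show that, for fixed $d$, a random simply branched cover of the sphere has index one with probability tending to $1$ as the genus grows. Finally, the analogous inequality for covers of an arbitrary compact Riemann surface is attained in every degree. The proofs use Ramanujan coverings of graphs and the homogenisation of a large number of branch points.
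\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected Riemann surface of genus $\gamma$, and let $g$ be a smooth metric in its conformal class. The eigenvalues of the problem $-\Delta_gu=\lambda u$, listed with multiplicity, are
\[
0=\lambda_0(X,g)<\lambda_1(X,g)\le\lambda_2(X,g)\le\dots\nearrow\infty .
\]
We are interested in the normalised first eigenvalue and in its supremum over the conformal class,
\[
\bar\lambda_1(X,g):=\lambda_1(X,g)\Area(X,g),\qquad \Lambda_1(X):=\sup_g\bar\lambda_1(X,g).
\]
We also use \emph{conical metrics} $\beta g$, where $\beta\ge0$ is smooth and has finitely many zeros. Their eigenvalues are the min-max values of $\int|\nabla f|^2\de v_g\big/\int f^2\beta\de v_g$. Allowing them does not change $\Lambda_1(X)$.

Let $(\Sph,g_0)$ be the unit sphere. Yang and Yau \cite{YY} proved that if there is a holomorphic map $\phi:X\to\Sph$ of degree $d\ge1$, then
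\begin{equation}\label{eq:YY}
\Lambda_1(X)\le8\pi d .
\end{equation}
The conical metric $\phi^*g_0$ has area $4\pi d$, and the three coordinates of $\phi$ are eigenfunctions with eigenvalue $2$. Following Montiel and Ros \cite{MR}, the \emph{index} of $\phi$ is the number of eigenvalues of $\phi^*g_0$ smaller than $2$, and its \emph{nullity} is the multiplicity of $2$. If $\phi$ has index one, then $\phi^*g_0$ attains the bound \eqref{eq:YY}. Conversely, if some metric attains it, then the composition of $\phi$ with a M\"obius transformation has index one, see \cite[Proposition 3.3]{CKM}.

In this paper we determine the degrees for which this happens and, up to a constant factor, the genus that each degree requires.

\subsection{Maps of index one in every degree}

For $d=1$, equality in \eqref{eq:YY} is the theorem of Hersch \cite{Hersch}. For $d=2$, Ross \cite{Ross} showed that the Gauss map of the Schwarz P surface, of genus three, has index one. Nayatani and Shoda \cite{NS} proved the same for the hyperelliptic map of the Bolza surface, and so found the maximum of $\bar\lambda_1$ in genus two. For $d\ge3$ we are not aware of any example in the literature, and the known results are obstructions.

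\begin{theorem}[Montiel--Ros \cite{MR}, Karpukhin \cite{Kar}]\label{thm:known}
Let $\phi:X\to\Sph$ be a holomorphic map of degree $d$ and index one. Then $d$ is the gonality of $X$, and $\phi$ is the only map of degree $d$ on $X$ up to M\"obius transformations. If $d\ge3$, then $\gamma\ge2d-1$.
\end{theorem}

The case $\gamma=4$ of the last assertion is due to Ros \cite{Ros06}. Our first result is that nothing obstructs index one once the genus exceeds a fixed multiple of the degree. A map is \emph{simply branched} if its critical points are nondegenerate and have distinct images.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\gamma\ge35(d-1)$. There exist a compact Riemann surface $X$ of genus $\gamma$ and a simply branched holomorphic map $\phi:X\to\Sph$ of degree $d$, index one and nullity three. The index and nullity persist under small displacements of the branch values. In particular, the Yang--Yau inequality \eqref{eq:YY} is attained for every $d$.
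\end{theorem}

\begin{remark}
By Theorem \ref{thm:known}, the linear dependence on $d$ cannot be improved. The estimate $\Lambda_1(X)\le(4(3-\sqrt5)\pi+o(1))\gamma$ of Ros \cite{Ros23} strengthens the necessary condition to $\gamma\ge(\frac{3+\sqrt5}{2}-o(1))d$. We do not expect the constant $35$ to be optimal, and we do not determine the least possible genus for any $d\ge3$.
\end{remark}

Several conformal invariants of these surfaces can be computed exactly. Let $V_c(n,X)$ be the conformal area of Li and Yau \cite{LY}, defined using branched conformal maps to $\mathbb S^n$.

\begin{cor}\label{cor:invariants}
The surfaces of Theorem \ref{thm:main} satisfy
\[
\Lambda_1(X)=8\pi d\qquad\text{and}\qquad V_c(n,X)=4\pi d\quad\text{for all }n\ge2 .
\]
The supremum $\Lambda_1(X)$ is attained by a three-parameter family of conical metrics of area $4\pi d$.
\end{cor}

\subsection{The index of a typical map}

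In genus zero, Ejiri and Kotani \cite{EK} proved that a generic map of degree $d$ has index $2d-1$. In large genus, index one becomes the rule.

Fix $d\ge2$ and put $b:=2\gamma+2d-2$. Choose points $y_1,\dots,y_b\in\Sph$ independently and uniformly. Then choose uniformly a homomorphism $\pi_1(\Sph\setminus\{y_1,\dots,y_b\})\to S_d$ which has transitive image and sends a small loop around each $y_i$ to a transposition. By the Riemann existence theorem, these data define a simply branched map $\phi_\gamma$ of degree $d$ on a surface of genus $\gamma$, and every such map arises in this way.

\begin{theorem}\label{thm:random}
For every $d\ge2$, the probability that $\phi_\gamma$ has index one and nullity three tends to $1$ as $\gamma\to\infty$.
\end{theorem}

\subsection{Covers of arbitrary Riemann surfaces}

The argument of Yang and Yau applies to any target. If $p:X\to M$ is a holomorphic map of degree $d$ between compact connected Riemann surfaces, then
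\begin{equation}\label{eq:transfer}
\Lambda_1(X)\le d\,\Lambda_1(M).
\end{equation}
This inequality is also attained in every degree.

\begin{theorem}\label{thm:general}
For every compact connected Riemann surface $M$ there is $C>0$ with the following property. For every $d\ge2$ there is a holomorphic map $p:X\to M$ of degree $d$, with $X$ connected of genus at most $Cd$, such that $\Lambda_1(X)=d\,\Lambda_1(M)$.
\end{theorem}

\subsection{A spectral gap for covers of equilateral surfaces}

Theorems \ref{thm:main} and \ref{thm:general} follow from an estimate which is uniform in the degree. An \emph{equilateral surface of side $s$} is a closed connected oriented surface glued along whole sides from Euclidean equilateral triangles of side $s$, no triangle being glued to itself. A function on a branched cover is \emph{new} if its sum over almost every fibre vanishes.

\begin{theorem}\label{thm:equilateral}
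Let $P$ be an equilateral surface of side $s$, and let $d\ge2$. There is a connected cover $\widetilde P\to P$ of degree $d$, branched only over vertices, such that
\begin{equation}\label{eq:gap}
\int_{\widetilde P}f^2\le\kappa s^2\int_{\widetilde P}|\nabla f|^2,
\qquad
\kappa:=\frac{3+2\sqrt2}{4}+\frac{9}{16\pi^2}+\frac1{48}<1.535,
\end{equation}
for every continuous new function $f$ which belongs to $H^1$ on each triangle.
\end{theorem}

The construction of surfaces with a spectral gap from cubic graphs goes back to Buser \cite{Buser}, see also Brooks and Makover \cite{BM}. For random covers of cusped hyperbolic surfaces, Hide and Magee \cite{HM} obtained a nearly optimal gap on new functions as the degree tends to infinity. Here we need an explicit gap in each degree. It comes from the theorem of Hall, Puder and Sawin \cite{HPS}, which extends the work of Marcus, Spielman and Srivastava \cite{MSS} on double covers of graphs.

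\subsection{Plan of the paper and strategy}

The spectrum of $\phi^*g_0$ consists of the spectrum of the round sphere and of the eigenvalues carried by new functions. Index one therefore means that the latter are at least $2$. Branch points couple the sheets, so a new function has to vary near them. If they are numerous and well spread, and if the monodromy mixes the sheets well enough, every new function has large energy.

In Section \ref{sec:applications} we deduce Theorems \ref{thm:main} and \ref{thm:general} and Corollary \ref{cor:invariants} from Theorem \ref{thm:equilateral}. The general facts on eigenvalues of covers used there are collected in Section \ref{sec:covers}. Theorem \ref{thm:equilateral} is proved in Section \ref{sec:equilateral}. Section \ref{sec:random} contains the proof of Theorem \ref{thm:random}, which depends only on Section \ref{sec:covers}.

\subsection{Notation}

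We write $E(f)$ for the Dirichlet energy, which is conformally invariant, and $|U|$ for the area of a set $U$. For a holomorphic map $p:X\to M$ of degree at least two and a conical metric $h$ on $M$, put
\[
\lnew(p,h):=\inf\Big\{E(f):\ f\in H^1(X)\text{ is new},\ \int_Xf^2\de v_{p^*h}=1\Big\}.
\]
For maps to the sphere, $\lnew(\phi):=\lnew(\phi,g_0)$.

\section{Applications to the Yang--Yau inequality}\label{sec:applications}

\subsection{Covers of the sphere}

By Lemma \ref{lem:split} below, a map $\phi:X\to\Sph$ has index one and nullity three as soon as $\lnew(\phi)>2$. We obtain such maps from a subdivision of the icosahedron due to Caspar and Klug \cite{CK}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: the base.} Let $P\subset\R^3$ be the surface of the regular icosahedron with centre $0$ and inradius $1$. Its edge length $a$ and circumradius $R$ satisfy
\[
a^2=42-18\sqrt5<1.751,\qquad R=\sqrt{1+a^2/3}<1.259 .
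\]
Put $\omega:=e^{i\pi/3}$ and $w:=2+\omega$, so that $|w|^2=7$. Identify each face of $P$, by an orientation-preserving similarity, with the triangle with vertices $0,w,\omega w$. Draw on it the trace of the equilateral tessellation of $\mathbb C$ with vertex set $\mathbb Z[\omega]$.

This tessellation is invariant under $z\mapsto\omega^2z+w$, which permutes the three vertices cyclically, so the pattern does not depend on the identification. It is also invariant under the half-turn $z\mapsto w-z$, so the patterns on adjacent faces fit together. We obtain a decomposition of $P$ into $140$ intrinsically equilateral triangles, with $210$ edges and $72$ vertices, whose side $s$ satisfies
\[
s^2=a^2/7<0.2502 .
\]
A triangle glued to itself would produce a vertex of total angle $\pi/3$, whereas all total angles are $5\pi/3$ or $2\pi$. Thus $P$ is an equilateral surface of side $s$.

\emph{Step 2: the cover.} Let $\widetilde P\to P$ be the cover of degree $d$ given by Theorem \ref{thm:equilateral}. Compose it with the radial projection $x\mapsto x/|x|$ and pull back the complex structure of $\Sph$. This gives a holomorphic map $\phi_0:X_0\to\Sph$ of degree $d$. Since $\widetilde P$ has $140d$ triangles, $210d$ edges and at least $72$ vertices, its genus $\gamma_0$ satisfies $2-2\gamma_0\ge72-70d$. In other words,
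\[
\gamma_0\le35(d-1).
\]

At an interior point $x$ of a face of the icosahedron, the differential of the radial projection has singular values $|x|^{-1}$ and $|x|^{-2}$, and $1\le|x|\le R$. Hence, almost everywhere,
\[
\mathrm dv_{g_0}=|x|^{-3}\de v_P\le\mathrm dv_P,
\qquad
|\nabla f|^2_{g_0}\de v_{g_0}\ge R^{-1}|\nabla f|_P^2\de v_P .
\]
These inequalities lift to the cover. For a continuous new function $f\in H^1(X_0)$, we deduce from \eqref{eq:gap} that
\[
\int_{X_0}f^2\de v_{\phi_0^*g_0}\le\kappa s^2R\,E(f),
\qquad
\kappa s^2R<1.535\cdot0.2502\cdot1.259<0.484 .
\]
Such functions are dense among new functions by Lemma \ref{lem:split}, so $\lnew(\phi_0)>2$.

\emph{Step 3: the genus and the branching.} Let $Z\subset\Sph$ consist of the branch values of $\phi_0$ and of $\gamma-\gamma_0$ further points. For small $\eps$, modify the cover over the discs of radius $\eps$ centred on $Z$, as follows.

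Over a branch value, each component is a disc mapped with some degree $m$. Replace it by a disc mapped with degree $m$ and with $m-1$ nondegenerate critical points. Over each further point, replace two of the $d$ discs by an annulus which covers the disc twice and has two critical points. All critical values can be chosen distinct. The covers of the boundary circles are unchanged, so the new pieces can be glued in.

The result is a connected simply branched cover $\phi_\eps$ of degree $d$, and its genus is $\gamma$ by the Riemann--Hurwitz formula. By Lemma \ref{lem:surgery}, $\lnew(\phi_\eps)>2$ when $\eps$ is small. We take $\phi:=\phi_\eps$.

Finally, a small displacement of the branch values is induced by a diffeomorphism of $\Sph$ which is $C^1$-close to the identity. It lifts to the covers, preserves new functions, and changes Rayleigh quotients by a factor close to $1$. The condition $\lnew>2$ is therefore preserved.
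\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:invariants}]
Li and Yau \cite{LY} proved that $\Lambda_1(X)\le2V_c(n,X)\le8\pi d$ whenever $X$ has a holomorphic map of degree $d$ to $\Sph$. Since $\bar\lambda_1(X,\phi^*g_0)=8\pi d$, both inequalities are equalities.

Let $\sigma$ be a M\"obius transformation with $\sigma^*g_0\le(1+\eta)g_0$. Then $\lnew(\sigma\circ\phi)\ge\lnew(\phi)/(1+\eta)$, which exceeds $2$ for small $\eta$. Thus $\phi^*\sigma^*g_0$ is a maximiser for all $\sigma$ near the identity. These metrics are parametrised by an open subset of $\mathrm{SO}(3)\backslash\mathrm{PSL}_2(\mathbb C)$, which has dimension three.
\end{proof}

\subsection{Covers of other surfaces}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We first recall the proof of \eqref{eq:transfer}. Fix smooth conformal metrics $g$ on $M$ and $\tilde g$ on $X$. The push-forward of $\mathrm dv_{\tilde g}$ under $p$ has the form $\beta\de v_g$. In a coordinate centred at a branch value, $\beta=O(|z|^{2/d-2})$, so $\beta\in L^q(M)$ for some $q>1$. Since $E(f\circ p)=d\,E(f)$, the min-max principle and Proposition \ref{prop:continuity} give
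\[
\bar\lambda_1(X,\tilde g)\le d\,\lambda_1(M,\beta g)\int_M\beta\de v_g\le d\,\Lambda_1(M).
\]

By a theorem of Petrides \cite{Pet}, there is a conical metric $h$ on $M$ such that $\bar\lambda_1(M,h)=\Lambda_1(M)$. A smooth triangulation of $M$ provides a bi-Lipschitz homeomorphism from an equilateral surface $P$ of side $1$ onto $(M,g)$. Divide each triangle of $P$ into $m^2$ triangles of side $1/m$, apply Theorem \ref{thm:equilateral}, and pull back the complex structure of $M$. Since $h\le C_1g$ for some $C_1$, the resulting map $p:X\to M$ satisfies
\[
\lnew(p,h)\ge cm^2,
\]
with $c>0$ independent of $m$ and $d$.

Fix $m$ so that $cm^2>\lambda_1(M,h)$. By Lemma \ref{lem:split}, $\lambda_1(X,p^*h)=\lambda_1(M,h)$, and so $\bar\lambda_1(X,p^*h)=d\,\Lambda_1(M)$. If the subdivided surface has $N$ triangles, Euler's formula shows that the genus of $X$ is at most $1+Nd/4$.
\end{proof}

\section{Eigenvalues of branched covers}\label{sec:covers}

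\subsection{Singular densities}

For a nonnegative density $\beta\not\equiv0$ in $L^q(M)$, $q>1$, we define $\lambda_k(M,\beta g)$ by the same min-max formula as for conical metrics. We use the following continuity result.

\begin{prop}[{\cite[Lemma 6.2]{KNPP}, \cite[Proposition 5.1]{GKL}}]\label{prop:continuity}
Let $q>1$. If nonnegative densities $\beta_n$ converge to $\beta\not\equiv0$ in $L^q(M)$, then $\lambda_k(M,\beta_ng)\to\lambda_k(M,\beta g)$ for every $k$. In particular,
\[
\lambda_1(M,\beta g)\int_M\beta\de v_g\le\Lambda_1(M).
\]
\end{prop}

\subsection{Old and new functions}

Let $p:X\to M$ be holomorphic of degree $d\ge2$, and let $h$ be a conical metric on $M$. For $f\in H^1(X)$, define almost everywhere on $M$
\begin{equation}\label{eq:F}
\bar f(y):=\frac1d\sum_{p(x)=y}f(x),\qquad F(y):=\Big(\sum_{p(x)=y}f(x)^2\Big)^{1/2}.
\end{equation}
We will use the standard fact that finite sets are removable: a function which is locally in $H^1$ away from a finite set and has finite energy belongs to $H^1$.

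\begin{lemma}\label{lem:split}
The following assertions hold.
\begin{enumerate}
\item[(i)] Below $\lnew(p,h)$, the metrics $p^*h$ and $h$ have the same eigenvalues, with the same multiplicities.
\item[(ii)] Continuous new functions are dense among the new functions in $H^1(X)$.
\item[(iii)] The function $F$ belongs to $H^1(M)$, with $E(F)\le E(f)$ and $\int_MF^2\de v_h=\int_Xf^2\de v_{p^*h}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over an evenly covered disc, $f$ is a $d$-tuple $(f_1,\dots,f_d)$ of functions, and
\[
\sum_i f_i^2=d\bar f^{\,2}+\sum_i(f_i-\bar f)^2,
\qquad
\sum_i|\nabla f_i|^2=d|\nabla\bar f|^2+\sum_i|\nabla(f_i-\bar f)|^2 .
\]
By removability, $\bar f\in H^1(M)$ and $\bar f\circ p\in H^1(X)$. Hence $H^1(X)$ is the direct sum of $p^*H^1(M)$ and the space of new functions, and the sum is orthogonal both for the energy and in $L^2(X,p^*h)$. Pulling back multiplies both quadratic forms by $d$. This proves (i).

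If $f$ is smooth, then $\bar f$ extends continuously to the branch values. Applying the bounded projection $f\mapsto f-\bar f\circ p$ to smooth approximations proves (ii). Assertion (iii) follows from $|\nabla F|^2\le\sum_i|\nabla f_i|^2$ and removability.
\end{proof}

\subsection{Semicontinuity under local surgery}

\begin{lemma}\label{lem:surgery}
Let $\phi:X\to\Sph$ be holomorphic of degree $d\ge2$. Let $Z\subset\Sph$ be a finite set containing its branch values, and let $U_\eps$ be the closed $\eps$-neighbourhood of $Z$. Suppose that the holomorphic maps $\phi_\eps:X_\eps\to\Sph$ are isomorphic to $\phi$ over $\Sph\setminus U_\eps$. Then
\[
\liminf_{\eps\to0}\lnew(\phi_\eps)\ge\lnew(\phi).
\]
\end{lemma}

\begin{proof}
We may assume that the lower limit $L$ is finite. Along a sequence $\eps\to0$, choose new functions $f_\eps$ of unit $L^2$ norm on $(X_\eps,\phi_\eps^*g_0)$ with $E(f_\eps)\to L$. By Lemma \ref{lem:split}(iii), the associated functions $F_\eps$ are bounded in $H^1(\Sph)$, and hence in $L^4(\Sph)$. Therefore
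\begin{equation}\label{eq:tight}
\int_{\phi_\eps^{-1}(U_\delta)}f_\eps^2=\int_{U_\delta}F_\eps^2\le\|F_\eps\|_{L^4}^2\,|U_\delta|^{1/2}\le C\delta,
\end{equation}
with $C$ independent of $\eps$ and $\delta$.

Regard $f_\eps$ as a function on $X\setminus\phi^{-1}(U_\eps)$. A subsequence converges to a new function $f$, weakly in $H^1$ and strongly in $L^2$ on compact subsets of $X\setminus\phi^{-1}(Z)$. By lower semicontinuity $E(f)\le L$, so $f\in H^1(X)$. By \eqref{eq:tight}, $f$ has unit norm. Thus $\lnew(\phi)\le L$.
\end{proof}

\section{Covers of equilateral surfaces}\label{sec:equilateral}

\subsection{Construction of the covers}

Let $\widetilde G\to G$ be a $d$-sheeted covering of finite graphs, possibly with multiple edges. The adjacency operator $A$ of $\widetilde G$ preserves the functions on vertices whose sum over each fibre vanishes. Its eigenvalues on that space are called new.

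\begin{theorem}[Hall--Puder--Sawin \cite{HPS}]\label{thm:HPS}
Let $G$ be a finite connected graph without loops, and let $\rho$ be the spectral radius of its universal covering tree. For every $d$, there is a $d$-sheeted covering of $G$ all of whose new eigenvalues are at most $\rho$.
\end{theorem}

Let $G$ be the dual graph of the equilateral surface $P$. It is connected, cubic and without loops, so $\rho=2\sqrt2$. Let $\widetilde G$ be given by Theorem \ref{thm:HPS}. Since $2\sqrt2<3$, the eigenvalue $3$ of $A$ is simple, and $\widetilde G$ is connected.

For each vertex of $\widetilde G$, take a copy of the corresponding triangle of $P$, and glue these copies along the sides prescribed by the edges of $\widetilde G$. We obtain an equilateral surface $\widetilde P$ with dual graph $\widetilde G$. The natural map $\widetilde P\to P$ is a cover of degree $d$, branched only over vertices.

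Let $B$ be the incidence operator of $\widetilde P$, which sends a function $u$ on edges to the function $(Bu)_T:=\sum_{e\subset\partial T}u_e$ on triangles. Then $BB^*=3I+A$. Both $B$ and $B^*$ preserve the condition of having zero sum over each fibre. Hence
\begin{equation}\label{eq:B}
\|Bu\|^2\le(3+2\sqrt2)\|u\|^2
\end{equation}
for every $u$ satisfying that condition, the norms being those of $\ell^2$.

\subsection{From the graph to the surface}

We transfer \eqref{eq:B} to the surface by Crouzeix--Raviart interpolation. This is the method used by Carstensen and Gedicke \cite{CG} and by Liu \cite{Liu} to certify lower bounds for eigenvalues. It needs one estimate on a single triangle.

\begin{lemma}\label{lem:triangle}
Let $T$ be an equilateral triangle of side $s$. If $v\in H^1(T)$ has mean zero on each side, then $\int_T\nabla v=0$ and
\[
\int_Tv^2\le\Big(\frac9{16\pi^2}+\frac1{48}\Big)s^2\int_T|\nabla v|^2 .
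\]
\end{lemma}

\begin{proof}
Place the origin at the centroid, and let $\nu$ be the outer normal. Both $\nu$ and $x\cdot\nu$ are constant on each side. The divergence theorem therefore gives
\[
\int_T\nabla v=0\qquad\text{and}\qquad2\int_Tv=-\int_Tx\cdot\nabla v .
\]
Since $\int_T|x|^2=|T|s^2/12$, the mean $v_T$ of $v$ satisfies $|T|v_T^2\le\frac{s^2}{48}\int_T|\nabla v|^2$. The first positive Neumann eigenvalue of $T$ is $16\pi^2/(9s^2)$, see \cite{McC}. Hence $\int_T(v-v_T)^2\le\frac{9s^2}{16\pi^2}\int_T|\nabla v|^2$, and we add the two bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equilateral}]
Let $u_e$ be the mean of $f$ on the edge $e$ of $\widetilde P$. Since $f$ is continuous and new, $u$ has zero sum over each fibre. On each triangle, let $\ell$ be the affine function which equals $u_e$ at the midpoint of each side $e$, and put $v:=f-\ell$. Gradients are taken triangle by triangle, and norms of functions are those of $L^2(\widetilde P)$.

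The function $v$ has mean zero on every side, and $\nabla\ell$ is constant on every triangle. By Lemma \ref{lem:triangle},
\begin{equation}\label{eq:v}
\|\nabla f\|^2=\|\nabla\ell\|^2+\|\nabla v\|^2,
\qquad
\|v\|^2\le\kappa_2s^2\|\nabla v\|^2,
\qquad
\kappa_2:=\frac9{16\pi^2}+\frac1{48}.
\end{equation}

The quadrature rule based on the three midpoints of a triangle $T$ is exact for quadratic polynomials. These midpoints lie at distance $s/(2\sqrt3)$ from the centroid, in directions making angles $2\pi/3$. It follows that
\[
\int_T\ell^2=\frac{|T|}3\sum_{e\subset\partial T}u_e^2,
\qquad
\int_T|\nabla\ell|^2=\frac{8|T|}{s^2}\Big(\sum_{e\subset\partial T}u_e^2-\frac13(Bu)_T^2\Big).
\]
Each edge belongs to two triangles. Summing over $T$ and using \eqref{eq:B}, we find
\[
\|\ell\|^2=\frac{2|T|}3\|u\|^2,
\qquad
\|\nabla\ell\|^2=\frac{8|T|}{s^2}\Big(2\|u\|^2-\frac13\|Bu\|^2\Big)\ge\frac{8|T|}{3s^2}(3-2\sqrt2)\|u\|^2 .
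\]
Thus $\|\ell\|^2\le\kappa_1s^2\|\nabla\ell\|^2$ with $\kappa_1:=(3+2\sqrt2)/4$. Together with \eqref{eq:v} and the Cauchy--Schwarz inequality, this yields
\[
\|f\|\le s\big(\sqrt{\kappa_1}\,\|\nabla\ell\|+\sqrt{\kappa_2}\,\|\nabla v\|\big)\le s\sqrt{\kappa_1+\kappa_2}\,\|\nabla f\| ,
\]
which is \eqref{eq:gap}.
\end{proof}

\section{Homogenisation of branch points}\label{sec:random}

In this section $d\ge2$ is fixed, and $c,C$ denote positive constants depending only on $d$. An event holds \emph{with high probability} if its probability tends to $1$ as $\gamma\to\infty$. By Lemma \ref{lem:split}, Theorem \ref{thm:random} follows from the next statement.

\begin{prop}\label{prop:random}
For every $L>0$, we have $\lnew(\phi_\gamma)\ge L$ with high probability.
\end{prop}

A small disc over which the cover is connected acts on new functions much like a Dirichlet obstacle in the crushed ice problem of Rauch and Taylor \cite{RT}. We show that such discs occupy a definite proportion of every region of the sphere.

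\subsection{Construction of good caps}

Fix closed discs $D_1,\dots,D_{d-1}$ whose concentric doubles are disjoint and contained in the unit disc $\D$. Put $\eps:=b^{-1/2}$, and choose a maximal family of pairwise disjoint closed spherical caps of radius $\eps$. Identify each cap $K$ of the family conformally with $\overline\D$, sending its centre to $0$.

We call $K$ \emph{marked} if it contains exactly $d-1$ branch values of $\phi_\gamma$, one in each $D_j$. We call it \emph{good} if it is marked and $\phi_\gamma^{-1}(K)$ is connected. Let $\mathcal G$ be the union of the good caps.

\begin{lemma}\label{lem:good}
Let $f$ be a new function for $\phi_\gamma$, and define $F$ by \eqref{eq:F}. Then
\[
\int_{\mathcal G}F^2\de v_{g_0}\le C\eps^2E(f).
\]
\end{lemma}

\begin{proof}
There are finitely many connected covers of $\overline\D$ of degree $d$ which are simply branched over the centres of the $D_j$. Each satisfies a Poincar\'e inequality for the pulled-back Euclidean area, and new functions have mean zero for that measure.

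Any choice of one point in each $D_j$ is the image of the centres under a homeomorphism of $\overline\D$ with uniformly bounded bi-Lipschitz constant. This homeomorphism lifts to the covers and preserves new functions. The spherical area on $K$ is comparable to $\eps^2$ times the Euclidean area on $\D$. For every good cap we therefore have
\[
\int_KF^2\de v_{g_0}\le C\eps^2\int_{\phi_\gamma^{-1}(K)}|\nabla f|^2 ,
\]
and it remains to sum over the good caps.
\end{proof}

\begin{lemma}\label{lem:density}
There is $\theta>0$, depending only on $d$, such that every fixed spherical cap $U$ satisfies $|\mathcal G\cap U|\ge\theta|U|$ with high probability.
\end{lemma}

\begin{proof}
By maximality of the family, $U$ contains at least $c|U|b$ of its caps when $b$ is large. Each cap has area $(\pi+o(1))/b$. By the multinomial formula, the probability that a given cap is marked tends to
\[
q_1:=e^{-1/4}\prod_{j=1}^{d-1}\frac{|D_j|}{4\pi}>0 .
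\]
The probability that two given caps are both marked does not depend on the pair, and it tends to $q_1^2$. By Chebyshev's inequality, $U$ contains at least $\frac12q_1c|U|b$ marked caps with high probability.

Now condition on the branch values. Choose a base point outside the caps and distinct from the $y_i$. Join it by disjoint arcs to each marked cap and to each branch value outside the marked caps. This gives standard generators of $\pi_1(\Sph\setminus\{y_1,\dots,y_b\})$, with product $1$, such that the $d-1$ loops belonging to a marked cap share the arc to that cap and otherwise stay inside it.

In these generators, the monodromy has the law of $b$ independent uniform transpositions $\tau_1,\dots,\tau_b$ conditioned on the event
\[
\mathcal A:=\{\tau_1\cdots\tau_b=1\text{ and }\langle\tau_1,\dots,\tau_b\rangle\text{ is transitive}\}.
\]
As $b$ tends to infinity through even values, the product becomes equidistributed in the alternating group, and the probability of transitivity tends to $1$. Thus $\mathbb P(\mathcal A)\to2/d!>0$.

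A marked cap is good precisely when its $d-1$ transpositions generate a transitive group. Before conditioning on $\mathcal A$, these events are independent and have a common probability $q_2>0$. By Chebyshev's inequality, at least a fraction $q_2/2$ of the marked caps in $U$ have this property with high probability. The same is true after conditioning, because $\mathbb P(\mathcal A)$ is bounded below. Multiplying by the area of a cap proves the lemma.
\end{proof}

\subsection{Divergence of the new eigenvalues}

\begin{proof}[Proof of Proposition \ref{prop:random}]
Fix $\delta\in(0,1)$, and cover $\Sph$ by finitely many caps $U$ of radius $\delta$, with overlap bounded by an absolute constant. By Lemma \ref{lem:density}, with high probability all of them satisfy $|\mathcal G\cap U|\ge\theta|U|$. Assume that this is the case.

Let $f$ be a new function, and let $F_U$ be the mean of $F$ on $U$. Then
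\[
\theta|U|F_U^2\le\int_{\mathcal G\cap U}F_U^2\le2\int_{\mathcal G\cap U}F^2+2\int_U(F-F_U)^2 .
\]
The Poincar\'e inequality on $U$ now gives
\[
\int_UF^2=|U|F_U^2+\int_U(F-F_U)^2\le C\int_{\mathcal G\cap U}F^2+C\delta^2\int_U|\nabla F|^2 .
\]
Summing over $U$ and applying Lemmas \ref{lem:good} and \ref{lem:split}(iii), we obtain
\[
\int f^2\de v_{\phi_\gamma^*g_0}=\int_{\Sph}F^2\de v_{g_0}\le C(\eps^2+\delta^2)E(f).
\]
The constant $C$ is independent of $\delta$ and $\gamma$. Choose $\delta$ with $2C\delta^2\le1/L$. Since $\eps\le\delta$ for large $\gamma$, we conclude that $\lnew(\phi_\gamma)\ge L$ with high probability.
\end{proof}

\end{document}
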